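\documentclass{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Negatively Curved K\"ahler Metrics on Complete Intersection Varieties of Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
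\maketitle

\begin{abstract}
We determine in how many directions the bisectional curvature of a complete intersection variety of high multidegree can be negative. In any projective manifold, for any codimension $c$ and any large multidegree, we construct smooth complete intersections, of dimension $n$, with a K\"ahler metric such that each of the forms $R(v,\bar v,\cdot,\bar{\cdot})$, $v\neq0$, has at least $\min(c,n)$ negative eigenvalues. In projective space this number is optimal for all $c$ and $n$, even among Hermitian metrics. Our metrics also have negative holomorphic sectional curvature. When $c\geq n$ the result is a metric form of Debarre's conjecture on the ampleness of the cotangent bundle.
\end{abstract}

\section{Introduction}

Let $X$ be a compact Hermitian manifold with Chern curvature $\Theta$. To each nonzero vector $v\in T_xX$ we attach the Hermitian form
$$B_v(w):=\langle\Theta(w,\bar w)v,v\rangle,\qquad w\in T_xX.$$
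If $B_v(v)<0$ for all $v$, the holomorphic sectional curvature is negative and $X$ is Kobayashi hyperbolic. If every $B_v$ is negative definite, the bisectional curvature is negative and $\Om_X$ is ample.

Now let $X\subset\bP^N$ be a generic complete intersection of dimension $n$, codimension $c$ and high multidegree. D. Brotbek proved in \cite{Bro14} that $X$ is hyperbolic if $2c\geq n$, that $\Om_X$ is numerically positive, big and almost everywhere ample if $c\geq n$, and that $\Om_X$ is ample if $c\geq n=2$. Hyperbolicity is now known in any codimension \cite{Siu15,Bro17}. Ampleness for all $c\geq n$, conjectured by O. Debarre \cite{Deb05}, was proved by D. Brotbek and L. Darondeau \cite{BD18} and by S.-Y. Xie \cite{Xie18}; see \cite{Den20,CR18} for effective bounds.

These results do not provide metrics. Indeed Y.-H. Du and S.-Y. Xie \cite{DX26} have constructed ample bundles with no Griffiths semipositive metric, and they raise the question of Griffiths positivity for the above cotangent bundles. The closest earlier theorem is due to J.-P. Mohsen \cite{Moh22}. He constructed complete intersections of large equal degrees whose induced metric has negative holomorphic sectional curvature if $c\geq 2n$, and negative bisectional curvature if $c\geq3n-1$. M. Ancona and D. Gayet \cite{AnG24} obtain negative bisectional curvature on most of the volume when $c\geq 2n-1$.

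In this paper we treat every codimension. For $c<n$ the forms $B_v$ cannot all be negative definite, and the problem is to find how many negative eigenvalues they can all have. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a complex projective manifold of dimension $N$, with a very ample line bundle $\cO(1)$ and a K\"ahler form $\omega$. Let $1\leq c<N$ and $n=N-c$. There is an integer $d_0$ such that, for all $d_1,\dots,d_c\geq d_0$, there is a nonempty Euclidean open set of smooth complete intersections $X\subset M$ of multidegree $(d_1,\dots,d_c)$ which carry a K\"ahler metric, in the class of $\omega|_X$, with the following properties.
\begin{enumerate}
\item For every $v\neq0$, the form $B_v$ has at least $\min(c,n)$ negative eigenvalues.\label{MSindex}
\item For every $v\neq0$, one has $B_v(v)<0$.\label{MSsec}
\end{enumerate}
If $M=\bP^N$, the number $\min(c,n)$ cannot be increased for any Hermitian metric on any nonlinear smooth complete intersection.
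\end{theorem}

For $c\geq n$ the metric has negative bisectional curvature. Since ampleness is Zariski open, this case implies Debarre's conjecture, and with it the statements of \cite{Bro14} on $\Om_X$. For $c<n$, statement \ref{MSindex} gives the best possible partial positivity of $\Om_X$ in the sense of Andreotti and Grauert. The theorem has two limitations: our $d_0$ is not effective, and the metrics are obtained on a Euclidean open set, not for a Zariski generic $X$.

The paper is organized as follows. Section \ref{obstruction} proves optimality. In section \ref{measures} we express the curvature linearly in the potential and introduce the dual measures. This use of the Hahn--Banach theorem follows D. Sullivan \cite{Sul76} and R. Harvey and H. B. Lawson \cite{HL83}; a related linear test for Hermitian metrics is used in \cite{DX26}. In section \ref{degeneration} we approximate a complete intersection by complete intersections of much higher degree, on which these measures satisfy additional equations. Perturbing reducible hypersurfaces is a classical source of hyperbolic examples (see \cite{SZ05}), and products of equations are used in \cite{Xie18} to reach all large degrees. In section \ref{negativity} we iterate this approximation. For $c<n$ condition \ref{MSindex} is not convex in the metric, so duality alone does not suffice. We follow a subspace on which $B_v\geq0$ through the iteration, and show that it can lose dimensions only if $v$ satisfies new equations.

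\section{An Obstruction in Projective Space}\label{obstruction}

The last assertion of Theorem \ref{main} is a metric version of an obstruction due to M. Schneider \cite{Sch92}.

\begin{proposition}
Let $X\subset\bP^N$ be a smooth connected nonlinear subvariety of dimension $n$ and codimension $c<n$. For any Hermitian metric on $X$, there is a vector $v\neq0$ such that $B_v$ is positive definite on a subspace of dimension $n-c$.
\end{proposition}

\begin{proof}
The pairs $(x,p)$, with $p$ in the embedded tangent space of $X$ at $x$, form a smooth irreducible variety of dimension $2n$. Its image by the second projection is not contained in $X$, since $X$ is not linear. The fibre over a general point $p$ of this image is thus a compact submanifold $G\subset X$ of dimension at least $2n-N=n-c$, and $p\notin X$. By the Euler sequence, $p$ defines a section $s$ of $T\bP^N(-1)$ which vanishes only at $p$. Along $G$ it takes values in $TX(-1)$.

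Equip $\cO(-1)$ with the Fubini--Study metric. Let $x$ be a maximum of $|s|^2$ on $G$, and let $v$ be a unit vector in the direction of $s(x)$. For $w\in T_xG$ we get
$$0\geq \partial_w\bar\partial_w\log|s|^2\geq |w|_{FS}^2-B_v(w).$$
Hence $B_v$ is positive definite on $T_xG$.
\end{proof}

\section{Curvature and Harmonic Measures}\label{measures}

We identify real $(1,1)$-forms with Hermitian forms, so that $\ddb\varphi(w)=\partial_w\bar\partial_w\varphi$. Lengths of tangent vectors are taken with respect to $\omega$. If $f$ is a tuple of sections of line bundles, $X_f$ denotes its zero set.

\subsection{Second order operators}

Let $\cD_x$ be the space of linear forms on $\cO_{M,x}$ that vanish on the constants and on $\mathfrak m_x^3$. These spaces form a vector bundle $\cD$, on which we fix a Hermitian norm. In coordinates, an element of $\cD_x$ reads $P=\sum a_{jk}\partial_j\partial_k+\sum u_j\partial_j$. Its symbol is the quadratic form $\sigma_P(\alpha)=\sum a_{jk}\alpha_j\alpha_k$ on $T_x^*M$, with polar form $\sigma_P(\alpha,\beta)$. For holomorphic functions one has
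\begin{equation}\label{rules}
\begin{gathered}
P(gh)=gP(h)+hP(g)+2\sigma_P(dg,dh),\\
P(\Phi\circ h)=\Phi'(h)P(h)+\Phi''(h)\sigma_P(dh).
\end{gathered}
\end{equation}

We write $\sigma_P=v\cdot w$ if $\sigma_P(\alpha)=\alpha(v)\alpha(w)$ for all $\alpha$. The operators whose symbol has this form, that is, has rank at most two, form a closed cone $\cC\subset\cD$. Let $S$ be the compact set of its unit vectors.

We say that $P\in\cC$ is \emph{tangent to} $f=(f_1,\dots,f_c)$ if it lies over $X_f$ and annihilates the ideal generated by the $f_i$. By (\ref{rules}), the last condition means that $P(f_i)=0$ and $\sigma_P(df_i,\cdot)=0$ for all $i$. Tangency is a closed condition on $(f,P)$. We denote by $\cC(f)$ the cone of operators tangent to $f$.

For a smooth function $\psi$, the number $P\bar P\psi$ does not depend on the coordinates, because $P\bar P(g\bar h)=P(g)\overline{P(h)}$. If $\omega'$ is a closed real $(1,1)$-form with local potential $\psi$, we set $Q_{\omega'}(P):=P\bar P\psi$. This is a Hermitian form on $\cD$. It is linear in $\omega'$ and compatible with restriction to submanifolds. For a K\"ahler metric $\omega'$, in normal coordinates,
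\begin{equation}\label{curv}
Q_{\omega'}(\partial_v\partial_w+\partial_u)=\omega'(u)-B_v(w).
\end{equation}
The kernel of the symbol is $T_xM$, on which $Q_{\omega'}=\omega'$. So over any compact set where $\omega'$ is positive definite, there is a constant $C$ with
\begin{equation}\label{coercive}
Q_{\omega'}(P)\geq C^{-1}|P|^2-C|\sigma_P|^2.
\end{equation}

\subsection{Levi forms of Hermitian forms}

Let $H$ be a smooth Hermitian form, not necessarily positive, on a holomorphic vector bundle $\cN$. We view $H$ as a function on the total space. In a local trivialization, its Levi form at $\xi\in\cN_x$, on the tangent vector $(w,\eta)\in T_xM\oplus\cN_x$, is
$$\cL_H(\xi;w,\eta)=\sum_{j,k}(\eta_j+\xi_j\partial_w)(\bar\eta_k+\bar\xi_k\bar\partial_w)H_{jk}.$$
It equals $H(\eta)$ when $\xi=0$. We measure $\xi$ and $\eta$ by means of a fixed metric and connection. For a real function $\varphi$,
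\begin{equation}\label{conformal}
\cL_{e^\varphi H}(\xi;w,\eta)=e^\varphi\big(\cL_H(\xi;w,\eta+\partial_w\varphi\,\xi)+\ddb\varphi(w)H(\xi)\big).
\end{equation}
Let $f$ be a holomorphic section of $\cN$. If $P$ lies over $X_f$ and $\sigma_P=v\cdot w$ with $df(w)=0$, then Leibniz's rule gives
\begin{equation}\label{link}
P\bar P\big(H(f)\big)=\cL_H\big(df(v);w,P(f)\big).
\end{equation}

We need one model. Let $\Gamma\subset\bC$ be the lattice of Gaussian integers, and write $A\xi=\sum A_j\xi_j$ for $A,\xi\in\bC^c$.

\begin{lemma}\label{model}
There exist an entire map $A:\bC\to\bC^c\setminus\{0\}$, a smooth $\Gamma$-periodic family $(h_t)_{t\in\bC}$ of Hermitian metrics on $\bC^c$, and $\kappa>0$, with the following property. Let $y$ be holomorphic on an open set $U\subset M$, and let $\chi\geq0$ be smooth with compact support in $U$. There is a constant $C$ such that, for all $r\geq1$, the form $H=\chi^2h_{ry}$ satisfies
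\begin{align*}
\cL_H(\xi;w,\eta)&\geq\big(\kappa r^2\chi^2|dy(w)|^2-C|w|^2\big)|\xi|^2&&\text{if }dy(w)\,A(ry)\xi=0,\\
\cL_H(\xi;w,\eta)&\geq-Cr^2|w|^2|\xi|^2&&\text{in all cases.}
\end{align*}
\end{lemma}

\begin{proof}
If $c=1$, take $A=1$ and $h$ constant. Otherwise write the Weierstrass function of $\Gamma$ as $\wp=\vartheta_1/\vartheta_0$, with $\vartheta_0,\vartheta_1$ entire and without common zero. Set $A=(\vartheta_0^{c-1-j}\vartheta_1^j)_{0\leq j<c}$. The kernel of $A$ is a subbundle $E$ of the trivial bundle on $\bC/\Gamma$, isomorphic to $\wp^*\cO_{\bP^1}(-1)^{\oplus(c-1)}$. As a sum of negative line bundles, $E$ has a metric which is strictly plurisubharmonic off the zero section. Extend it to a metric $h^0$ on the trivial bundle.

At a point of $E$, the Levi form of $|A\xi|^2/|A|^2$ is semipositive and vanishes only on the vectors tangent to $E$. By compactness, if we add a large multiple of this function to $h^0$, we get a metric $h$ with $\cL_h(\xi;w,\eta)\geq\kappa|w|^2|\xi|^2$ for all $\xi\in E$. The same inequality is trivial when $w=0$. As the curvature of $h$ is bounded, $\cL_h\geq-C|w|^2|\xi|^2$ everywhere.

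In all cases we conclude by pulling back by $ry$ and applying (\ref{conformal}). Indeed $\chi^2\ddb\log\chi^2$ is bounded, and $\cL_H=0$ where $\chi=0$.
\end{proof}

\subsection{Duality}

\begin{lemma}\label{duality}
Let $T$ be a compact metric space, $V\subset C(T,\bR)$ a linear subspace, and $g\in C(T,\bR)$. If $\int g\,d\mu<0$ for every probability measure $\mu$ annihilating $V$, then some $e\in V$ satisfies $e>g$. In particular, if no probability measure annihilates $V$, then $V$ contains a positive function.
\end{lemma}

\begin{proof}
Otherwise $V-g$ misses the open convex cone of positive functions. By the Hahn--Banach theorem there is a probability measure $\mu$ with $\int(e-g)d\mu\leq0$ for all $e\in V$. It annihilates $V$, and $\int g\,d\mu\geq0$.
\end{proof}

\begin{definition}
A probability measure $\mu$ on $S$ is \emph{harmonic} if $\int P\bar P\psi\,d\mu=0$ for all smooth functions $\psi$ on $M$. A compactly supported finite positive measure $\nu$ on the triples $(\xi;w,\eta)$ is \emph{harmonic} if $\int\cL_H\,d\nu=0$ for all smooth Hermitian forms $H$ on $\cN$.
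\end{definition}

The harmonic measures on $S$ form a weakly compact set.

\begin{lemma}\label{null}
Let $h,h'$ be holomorphic functions on an open subset of $M$.
\begin{enumerate}
\item If $\mu$ is harmonic, then $\sigma_P(dh,dh')=0$ for $\mu$-almost every $P$ over $\{h=h'=0\}$.
\item If $\nu$ is harmonic, then $dh(w)\xi=0$ for $\nu$-almost every triple over $\{h=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a cutoff function, and let $\varrho\in C_c^\infty(\bC)$ be equal to $|t|^4$ near $0$. As $\eps\to0$, the functions $P\bar P(\chi\eps^4\varrho(h/\eps))$ stay bounded on $S$. They converge pointwise to $4\chi|\sigma_P(dh)|^2$ over $\{h=0\}$, and to $0$ elsewhere. So $\sigma_P(dh)=0$ almost everywhere over $\{h=0\}$, and the first point follows by polarization. For the second, argue in the same way with $H=\chi\eps^2\varrho(h/\eps)|\xi|^2$, where now $\varrho=|t|^2$ near $0$.
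\end{proof}

\section{Degenerating Complete Intersections}\label{degeneration}

\subsection{One equation}\label{one}

Let $g,g'$ be sections of $\cO(p),\cO(p')$, where $p,p'$ are coprime positive integers. Put $f=gg'$ and $D=p+p'$. Let $\ell\neq0$ be a section of $\cO(1)$. On the affine open set $U=\{\ell\neq0\}$ we use $\ell$ to identify sections with functions. Let $z=\zeta/\ell^e$, with $e\geq1$, be a regular function on $U$.

Fix $R\geq1$. For large $d$ we write $d=sp+s'p'$, with $s,s'=d/D+O(1)$. We set
$$\Psi(t)=\prod_{\gamma\in\Gamma,\ |\gamma|\leq Rm}(t-\gamma/m),$$
where $m$ is the largest integer for which $e\deg\Psi\leq d$. Thus $m^2$ and $d$ have the same order of magnitude. For $j=0,1$ we define a section of $\cO(d+jD)$ by
$$F^j=g^{s+j}(g')^{s'+j}-(1+R)^{-2d}\,\ell^{d+jD}\Psi(z).$$
Choose a metric on $\cO(1)$ for which $g,g',\ell,\zeta$ have norm at most $1$. The second term of $F^j$ has norm at most $(1+R)^{-d}$, so that
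\begin{equation}\label{confine}
|f|^{d+1}\leq(1+R)^{-d}\quad\text{on }\{F^0F^1=0\}.
\end{equation}

\begin{lemma}\label{oscillation}
Let $\mu_{R,d}$ be harmonic measures carried by $\cC(F^0F^1)$. Suppose that $\mu_{R,d}\to\mu_R$ along a sequence $d\to\infty$, and that $\mu_R\to\mu$ along a sequence $R\to\infty$. Then $\mu$-almost every $P$ lies over $\{f=0\}$ and, if it lies over $U$, satisfies
$$\sigma_P(dz)=\sigma_P(dz,df)=0.$$
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{confine}). Every point of $U\cap\{f=0\}$ has a neighborhood contained, for all large $R$, in
$$U_R=\{x\in U:\ |z|<R/2,\ f\neq1\}.$$
So we fix $R$ and prove the two equations for $\mu_R$ over $U_R$.

On $U$ we have $F^1-F^0=g^s(g')^{s'}(f-1)$. Hence at a point of $U_R$ where $F^0F^1=0$ and $\Psi(z)\neq0$, exactly one $F^j$ vanishes, and $gg'\neq0$. An operator $P\in\cC(F^0F^1)$ over such a point annihilates the ideal of the local function
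$$h=(s+j)\log g+(s'+j)\log g'-\log\Psi(z)+\mathrm{const}.$$

\emph{The equation $\sigma_P(dz)=0$.} Let $\chi\geq0$ be smooth with compact support in $U_R$, and let $\delta>0$ be small. The constants below do not depend on $\delta$ or $d$. Suppose that $m\geq1/\delta$, that $|z|\leq R/2$, and that
\begin{equation}\label{annulus}
\delta\leq|mz-\gamma_0|\leq2\delta\quad\text{for some }\gamma_0\in\Gamma.
\end{equation}
Then $\sum_{|\gamma|\leq Rm}|z-\gamma/m|^{-1}\leq Cm^2$. Since $\log t\geq-1/t$, we get
$$|(\log\Psi)'(z)|\leq Cm^2,\qquad\log|\Psi(z)|\geq-Cm^2.$$

Next, $(\log\Psi)''(z)=-m^2\sum(mz-\gamma)^{-2}$. We claim that the terms with $\gamma\neq\gamma_0$ in this last sum have a bounded total. Replacing $mz$ by $\gamma_0$ changes it by $O(\sum|\gamma-\gamma_0|^{-3})=O(1)$. The terms with $0<|\gamma-\gamma_0|\leq Rm/4$ then cancel, by the symmetry of order four of $\Gamma$. There remain $O(m^2)$ terms of size $O(m^{-2})$. This proves the claim, and so
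$$|(\log\Psi)''(z)|\geq m^2/(8\delta^2).$$

Let $P\in S\cap\cC(F^0F^1)$ lie over a point of the support of $\chi$ where (\ref{annulus}) holds. The equation $F^j=0$ and the lower bound on $|\Psi|$ show that $|g|,|g'|\geq1/C$ at this point. By (\ref{rules}), the equation $P(h)=0$ reads
$$(\log\Psi)''(z)\,\sigma_P(dz)=(s+j)P(\log g)+(s'+j)P(\log g')-(\log\Psi)'(z)P(z).$$
The right hand side is $O(m^2)$, and therefore $|\sigma_P(dz)|\leq C\delta^2$.

Choose a smooth $\Gamma$-periodic function $\Lambda$ of mean $1$, supported at distance between $\delta$ and $2\delta$ from $\Gamma$, with $0\leq\Lambda\leq C\delta^{-2}$. Solve $\partial_t^2\bar\partial_t^2\Phi=1-\Lambda$ on $\bC/\Gamma$. On $S$ we have
$$P\bar P\big(m^{-4}\chi\,\Phi(mz)\big)=\chi|\sigma_P(dz)|^2\big(1-\Lambda(mz)\big)+O_\delta(1/m).$$
Since $\mu_{R,d}$ is harmonic,
$$\int\chi|\sigma_P(dz)|^2d\mu_{R,d}\leq C\delta^{-2}\delta^4+O_\delta(1/m).$$
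We let $d\to\infty$ and then $\delta\to0$.

\emph{The equation $\sigma_P(dz,df)=0$.} The forms
$$\beta_j=\tfrac Dd\big((s+j)g'dg+(s'+j)g\,dg'\big)$$
converge to $df$ as $d\to\infty$. We claim that $\mu_{R,d}$-almost every $P$ over $U_R$ satisfies
$$\sigma_P(\beta_j,dz)^2=\sigma_P(\beta_j)\,\sigma_P(dz)$$
for some $j$. Where $\Psi(z)\neq0$, this follows from $\sigma_P(dh,\cdot)=0$, because $dh$ is a nonzero multiple of $\beta_j$ plus a multiple of $dz$. Where $\Psi(z)=0$, one of $g,g'$ vanishes, and both sides are zero almost everywhere by Lemma \ref{null}. In the limit, $\sigma_P(df,dz)^2=\sigma_P(df)\sigma_P(dz)=0$.
\end{proof}

\subsection{Several equations}

We say that $f=(f_1,\dots,f_c)$ is \emph{split} if $f_i=g_ig_i'$, where all the $g_i$ have degree $p$, all the $g_i'$ have degree $p'$, and $p,p'$ are coprime positive integers. Then $f$ is a section of $\cN=\cO(D)^{\oplus c}$, with $D=p+p'$.

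For $1\leq i\leq c$, let $\ell_i\neq0$ be a section of $\cO(1)$ and let $y_i$ be a regular function on $U_i=\{\ell_i\neq0\}$. Let $\cK\subset\cC$ be the closed cone of the operators over $X_f$ such that
\begin{enumerate}
\item[(K1)] $\sigma_P(df_i,df_j)=0$ for all $i,j$;
\item[(K2)] $\sigma_P(dy_i,df_j)=0$ for all $j$, if $P$ lies over $U_i$;
\item[(K3)] $\prod_i\sigma_P(dy_i)=0$, if $P$ lies over $\bigcap_iU_i$.
\end{enumerate}
When $\sigma_P=v\cdot w$, condition (K1) says that $df(v)=0$ or $df(w)=0$. Let $\rho:\cC\to\bR_{\geq0}$ be a continuous function, homogeneous of degree two, with zero set $\cK$.

We call a sequence of multidegrees \emph{divergent} if $\min_id_i$ tends to infinity along it.

\begin{proposition}\label{round}
Let $f$ be split, let a divergent sequence of multidegrees be given, and let $\eps>0$. There exist a term $(d_1,\dots,d_c)$ of the sequence, sections $F_i^j$ of $\cO(d_i+jD)$ for $j=0,1$, and a smooth real function $\psi$, with the following properties. The zero set of $F=(F_i^0F_i^1)_{1\leq i\leq c}$ lies within distance $\eps$ of $X_f$, and
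$$P\bar P\psi\geq\rho(P)/\eps-\eps|P|^2\quad\text{for all }P\in\cC(F).$$
\end{proposition}

\begin{proof}
Let $A_L$ be the Taylor polynomial of degree $L$ of the map $A$ of Lemma \ref{model}. We apply the construction of section \ref{one} to $f_i$, $\ell_i$, $d_i$ and
$$z_i=y_i+\lambda A_L(ry_i)f,$$
where $f$ is viewed as a map $U_i\to\bC^c$. We let the parameters tend to infinity in the following order: first the multidegree, then $R$, then $L$, then $\lambda$, and finally $r$.

We claim that every iterated subsequential limit of harmonic measures carried by the cones $\cC(F)$ is carried by $\cK$. Granting this, compactness and (\ref{confine}) provide parameters for which $X_F$ lies within distance $\eps$ of $X_f$, and $\int\rho\,d\mu<\eps^2$ for all harmonic $\mu$ carried by $\cC(F)$. Lemma \ref{duality} then gives $\psi$.

By Lemma \ref{oscillation}, the measures obtained after the first three limits lie over $X_f$. Over $U_i$ they satisfy $\sigma_P(dz_i)=\sigma_P(dz_i,df_i)=0$, with $A$ in place of $A_L$. By Lemma \ref{null} they satisfy (K1). Write $\sigma_P=v\cdot w$ with $df(w)=0$, and put $\xi=df(v)$. Over $U_i$ the two equations become
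\begin{equation}\label{two}
\big(dy_i(v)+\lambda A(ry_i)\xi\big)dy_i(w)=0,\qquad\xi_i\,dy_i(w)=0.
\end{equation}
If $\xi=0$, the first one gives (K3). If some $\xi_i$ is nonzero, the second one gives (K3). Conditions (K1) and (K3) persist in the remaining limits.

The first equation in (\ref{two}) can be written
$$\lambda^{-1}\sigma_P(dy_i)+2\sigma_P\big(dy_i,A(ry_i)df\big)=0.$$
After the limit $\lambda\to\infty$ we thus get harmonic measures $\mu_r$ for which $dy_i(w)A(ry_i)\xi=0$ over $U_i$. We test them against the function $\chi^2h_{ry_i}(f)$, where $\chi\geq0$ has compact support in $U_i$. The product $|w||\xi|$ is bounded by a multiple of $|\sigma_P|$. So (\ref{link}) and Lemma \ref{model} give
$$\kappa r^2\int\chi^2|dy_i(w)|^2|\xi|^2d\mu_r\leq C.$$
Since $dy_i(w)\xi_j=2\sigma_P(dy_i,df_j)$, the limit $r\to\infty$ yields (K2).
\end{proof}

\section{Negativity of the Curvature}\label{negativity}

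From now on we write
$$q=\max(n-c,0)+1,\qquad n=ac+b\quad\text{with }0\leq b<c.$$
Statement \ref{MSindex} of Theorem \ref{main} says that no $B_v$ is semipositive on a subspace of dimension $q$.

\subsection{Choice of the pencils}\label{pencils}

Fix a split $f^*$ whose zero set $X^*$ has dimension $n$. By a \emph{pencil} we mean a pair of sections $\ell$ of $\cO(1)$ and $\tau$ of $\cO(n)$. It defines a function $y=\tau/\ell^n$ on $U=\{\ell\neq0\}$. Its \emph{members} are the sets $\{\tau=t\ell^n\}$, for $t\in\bC$, and $\{\ell=0\}$. A vector $w\in T_xM$ is \emph{vertical} for the pencil if $x\notin U$ or $dy(w)=0$. This is a closed condition. The form $\alpha=\ell^{n+1}dy$ extends to a section of $\Om_M(n+1)$.

We use pencils indexed by $0\leq k\leq K$ and $1\leq i\leq c$. Let $\cF_k$ be the set of vectors which are vertical for the $c$ pencils of first index $k$. For $J\subset\{1,\dots,K\}$ we put $\cF_J=\bigcap_{k\in J}\cF_k$, with $\cF_\emptyset=TM$. Let $Z_k$ be the closed set of pairs $(v,w)$, tangent at the same point $x$, such that
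$$\prod_{i=1}^c\ell_{ki}(x)\,\alpha_{ki}(v)\,\alpha_{ki}(w)=0.$$
This is condition (K3) for the symbol $v\cdot w$ and the functions $y_{ki}$.

\begin{lemma}\label{choice}
One can choose $K\geq n$ and the pencils so that
\begin{enumerate}
\item $Z_1\cap\dots\cap Z_K$ contains no pair of nonzero vectors;
\item any $n$ members of $n$ distinct pencils meet $X^*$ in a finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cO(1)$ is very ample, any given pair of unit vectors lies outside $Z_k$ for suitable pencils. By compactness, the first property holds for some $K\geq n$ and for a nonempty open set of choices.

It remains to see that the second property holds for a general choice. Take the $\ell_{ki}$ in general position with respect to $X^*$. Fix $n$ pencils and a value in $(\bP^1)^n$ of their parameters, and cut $X^*$ by the corresponding members, starting with those at infinity. If the result is infinite, some $\tau-t\ell^n$ vanishes on a positive dimensional component of the preceding intersection. This imposes at least $n+1$ linear conditions on $\tau$. As the parameters vary in dimension $n$, it never happens for general $\tau_{ki}$.
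\end{proof}

\begin{lemma}\label{dimension}
Let $X\subset M$ be a closed algebraic subset which meets any $n$ members of $n$ distinct pencils in a finite set. There are subspaces $V_x\subset T_xM$, for $x\in X$, such that
\begin{enumerate}
\item the vectors of $V_x$ which are vertical for $j$ given pencils form a space of dimension at most $\max(n-j,0)$;
\item for any bundle $\cN$ and any harmonic measure $\nu$ over $X$, almost every triple with $\xi\neq0$ has $w\in V_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $X$ into finitely many smooth locally closed subvarieties $\Sigma$. We require that each $\Sigma$ be contained in, or disjoint from, each $U_{ki}$. We also require that every tuple of those $y_{ki}$ which are defined on $\Sigma$ have constant rank on $\Sigma$. Set $V_x=T_x\Sigma$ for $x\in\Sigma$.

The space in the first point is then the tangent space of a submanifold of $X$ contained in $j$ members of distinct pencils. Their intersection with $X$ has dimension at most $\max(n-j,0)$, since members are ample divisors. The second point follows from Lemma \ref{null}, applied to local equations of the strata.
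\end{proof}

We apply this to $X^*$ and to the trivial line bundle, with $\xi=1$ and $\eta=0$. It shows that no probability measure on the unit vectors over $X^*$ which are vertical for at least $n$ pencils annihilates all the functions $\ddb\varphi(w)$. By Lemma \ref{duality}, there is a smooth $\varphi_1$ with $\ddb\varphi_1(w)>0$ for all these vectors. The same inequality holds over a compact neighborhood $Y$ of $X^*$, \emph{which we fix from now on}. Since $\ddb\varphi_1$ has integral zero on every complete curve, each closed algebraic subset of $M$ contained in $Y$ satisfies the hypothesis of Lemma \ref{dimension}.

Consider now the compact set of unit vectors $w$ over $Y$ that lie in some $\cF_J$ with $|J|=a$ and satisfy $\ddb\varphi_1(w)\leq0$. None of them is vertical for all of $y_{01},\dots,y_{0b}$, because $ac+b=n$. So there are smooth functions $\chi_j\geq0$, with compact support in $U_{0j}$, such that
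$$\theta=\sum_{j=1}^b\chi_j^2|dy_{0j}|^2$$
is positive on this set. Taking for $\varphi_0$ a small positive multiple of $\varphi_1$, we obtain $\delta_0>0$ such that
\begin{equation}\label{phi0}
\theta+\ddb\varphi_0\geq2\delta_0\,\omega\quad\text{on }\cF_J\text{ over }Y,\text{ whenever }|J|=a.
\end{equation}

\subsection{A metric on the normal bundle}

The operators of the cone $\cK$ need not be tangent to $f$. The next lemma will restore tangency. It is essential that $C_0$ does not depend on $f$.

\begin{lemma}\label{normal}
There is a constant $C_0>0$ with the following property. Let $f$ be split with $X_f\subset Y$, let $\varphi$ be a smooth real function with $\ddb\varphi>-\omega$ at the points of $X_f$, and let $\eps>0$ and $1\leq k\leq K$. There exist a Hermitian form $H$ on $\cN$, a number $\delta>0$, and subspaces $\cN'_x\subset\cN_x$ of codimension at most $b$, such that the following holds for every $x\in X_f$ and every unit vector $w\in T_xM$.
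\begin{enumerate}
\item One has $\cL_H(\xi;w,\eta)\geq\delta(|\xi|^2+|\eta|^2)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\xi=0$;
\item[(b)] $\ddb\varphi(w)\geq C_0$;
\item[(c)] $w\in\cF_J$ with $|J|c\geq n$;
\item[(d)] $w\in\cF_J$ with $|J|=a$, and $\xi\in\cN'_x$.
\end{enumerate}
\item If $w_1,\dots,w_q\in\cF_k\cap T_xM$ are orthonormal, then for all $\xi,\eta,\eta_1,\dots,\eta_q$,
$$\cL_H(\xi;w,\eta)+\eps\sum_{j=1}^q\cL_H(\xi;w_j,\eta_j)\geq\delta(|\xi|^2+|\eta|^2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a metric $H_0$ which works in cases (a), (b) and (d). For $r\geq1$, define $\cN'_x$ by the equations $A(ry_{0j}(x))\xi=0$, for those $j\leq b$ such that $x\in U_{0j}$. The union of the $\cN'_x$ is closed. On the trivial bundle of rank $c$ consider the metric
$$G=|\xi|^2+\sum_{j=1}^b\chi_j^2\,h_{ry_{0j}}.$$
It is comparable to $|\xi|^2$, uniformly in $r$. By Lemma \ref{model} there are constants $\kappa_1,C_1>0$, independent of $r$, $f$ and $\varphi$, such that for unit $w$
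$$\cL_G\geq(\kappa_1r^2\theta(w)-C_1)G(\xi)\ \text{ if }\xi\in\cN'_x,\qquad\cL_G\geq-C_1r^2G(\xi)\ \text{ always.}$$
Let $H_0$ be the tensor product of $\exp(\kappa_1r^2(\varphi_0+\delta_0\varphi))\,G$ with a metric on $\cO(D)$. Let $C_D$ be a bound for the curvature of this last metric, and let $C_2$ be a bound for $\ddb\varphi_0$. By (\ref{conformal}) and (\ref{phi0}),
\begin{align*}
\cL_{H_0}&\geq\big(r^2(\kappa_1\delta_0C_0-\kappa_1C_2-C_1)-C_D\big)H_0(\xi)&&\text{in case (b),}\\
\cL_{H_0}&\geq\big(\kappa_1\delta_0r^2-C_1-C_D\big)H_0(\xi)&&\text{in case (d).}
\end{align*}
We fix $C_0$ with $\kappa_1\delta_0C_0>\kappa_1C_2+C_1$; this does not involve $f$ or $\varphi$. Then we take $r$ large. We obtain $\cL_{H_0}>0$ in cases (a), (b) and (d), as soon as $(\xi,\eta)\neq0$.

Let $T$ be the disjoint union of two compact sets: the data of the first point, normalized by $|\xi|^2+|\eta|^2=1$, and those of the second point, normalized by $|\xi|^2+|\eta|^2+\sum|\eta_j|^2=1$. The left hand sides of our inequalities define a function on $T$ which is linear in $H$. It suffices to find $H$ for which this function is positive.

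If there is none, Lemma \ref{duality} gives a probability measure on $T$ annihilating all these functions. Summing its images in the space of triples, with weights $1$ and $\eps$, we get a harmonic measure over $X_f$. By Lemma \ref{dimension}, we have $\xi=0$ almost everywhere in case (c). The same is true on the second part of $T$, because $\dim(V_x\cap\cF_k)\leq q-1$. The function associated with $H_0$ is therefore positive almost everywhere, a contradiction.
\end{proof}

By (a), the form $H$ is positive definite along $X_f$.

\subsection{Configurations}

A \emph{configuration} $(v,W,P)$ at $x$ consists of a unit vector $v\in T_xM$, a nonzero subspace $W\subset T_xM$, and a linear map $w\mapsto P_w$ from $W$ to $\cD_x$ such that $\sigma_{P_w}=v\cdot w$. It is \emph{tangent to} $f$ if all the $P_w$ are.

A pair $(\omega',\varphi)$ is \emph{admissible for} $f$ if $\omega'=\omega+\ddb\psi$, where $\psi$ and $\varphi$ are smooth real functions on $M$, and if $\omega'>0$ and $\ddb\varphi>-\omega$ on $T_xM$ for all $x\in X_f$. For $J\subset\{1,\dots,K\}$ we set
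$$q_J=\max\big(n-(|J|+1)c,\,0\big)+1,$$
so that $q_\emptyset=q$.

\begin{definition}
Let $0\leq k\leq K$. A configuration is \emph{$k$-bad} for $(\omega',\varphi)$ if
\begin{enumerate}
\item[(B1)] $Q_{\omega'}(P_w)\leq0$ for all $w\in W$;
\item[(B2)] $(v,w)\in Z_j$ for all $w\in W$ and $1\leq j\leq k$;
\item[(B3)] either $W=\bC v$ (\emph{sectional type}), or there is $J\subset\{1,\dots,k\}$ such that $\dim W=q_J$, $v\in\cF_J$ and, when $J\neq\emptyset$, $\ddb\varphi(v)\leq C_0$ (\emph{type $J$}).
\end{enumerate}
We say that $f$ is \emph{$k$-obstructed} if every pair admissible for $f$ has a $k$-bad configuration tangent to $f$.
\end{definition}

These conditions are closed, and there are finitely many types. By (\ref{coercive}), condition (B1) bounds $P$ over any compact set where $\omega'>0$. This will allow us to extract convergent subsequences of constant type.

\begin{proposition}\label{step}
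Let $1\leq k\leq K$, and let $f$ be split, with $X_f$ in the interior of $Y$. Suppose that a divergent sequence of multidegrees has the following property: for each of its terms $(d_i)$, every $F=(F_i^0F_i^1)_i$ with $\deg F_i^j=d_i+jD$ and with $X_F$ in the interior of $Y$ is $(k-1)$-obstructed. Then $f$ is $k$-obstructed.
\end{proposition}

\begin{proof}
Let $\cK$ be the cone associated with $f$ and $y_{k1},\dots,y_{kc}$. We say that a configuration lies in $\cK$ if all the $P_w$ do.

\emph{Step 1. Every pair $(\omega',\varphi)$ admissible for $f$ has a $(k-1)$-bad configuration lying in $\cK$.}

Take $F$ and $\psi$ from Proposition \ref{round}, with $\eps$ small. Applied to first order operators, the inequality of that proposition shows that $\omega'+\ddb\psi$ is positive on $\ker dF$ along $X_F$. So, for large $C$, the pair $(\omega'+\ddb(\psi+C|F|^2),\varphi)$ is admissible for $F$. It therefore has a $(k-1)$-bad configuration tangent to $F$. Since $P\bar P|F|^2=0$ on $\cC(F)$, this configuration satisfies
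$$Q_{\omega'}(P_w)+\rho(P_w)/\eps-\eps|P_w|^2\leq0.$$
By (\ref{coercive}), $P$ stays bounded as $\eps\to0$, and hence $\rho(P_w)\to0$. Any limit configuration has the required properties.

\emph{Step 2. In Step 1 we may also require that $df(v)=0$ if the type is $J\neq\emptyset$.}

Apply Step 1 to the admissible pair $(\omega',\varphi+t|f|^2)$. For these types we get $\ddb\varphi(v)+t|df(v)|^2\leq C_0$, and we let $t\to\infty$.

\emph{Step 3. Restoring tangency.}

Fix a pair $(\omega',\varphi)$ admissible for $f$, and write $Q=Q_{\omega'}$. Fix $\eps>0$, and take $H$, $\delta$ and $\cN'$ from Lemma \ref{normal}. For $t>0$, the pair $(\omega'+t\,\ddb(H(f)),\varphi)$ is admissible for $f$. Let $(v,W,P)$ be the configuration given for it by Step 2. By (K3), it satisfies (B2) at stage $k$.

We claim that there is a subspace $W'\subset W$ such that $(v,W',P)$ satisfies (B3) at stage $k$ and, for all unit $w\in W'$,
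\begin{equation}\label{key}
Q(P_w)+\eps\sum_jQ(P_{w_j})+t\delta\big(|df(v)|^2+|df(w)|^2+|P_w(f)|^2\big)\leq0.
\end{equation}
Here $(w_j)$ is an orthonormal basis of $W'$.

Suppose first that $df(v)\neq0$. By (K1) we have $df|_W=0$, so the type is not sectional. By Step 2 it is $J=\emptyset$, and $\dim W=q$. By (K2), $W\subset\cF_k$. In view of (\ref{link}), condition (B1) reads
$$Q(P_w)+t\,\cL_H\big(df(v);w,P_w(f)\big)\leq0.$$
We add to it $\eps$ times the same inequalities for the $w_j$. The second point of Lemma \ref{normal} then gives (\ref{key}) with $W'=W$.

Suppose now that $df(v)=0$. Condition (B1) reads
$$Q(P_w)+t\,\cL_H\big(df(w);v,P_w(f)\big)\leq0.$$
It is enough to choose $W'$ so that the first point of Lemma \ref{normal} applies to this Levi form for all $w\in W'$. Indeed we then have $Q(P_{w_j})\leq0$, and (\ref{key}) follows.

If $df|_W=0$, or if $\ddb\varphi(v)\geq C_0$, we take $W'=W$, keep the type, and use (a) or (b). Otherwise the configuration has some type $J\subset\{1,\dots,k-1\}$, we have $\ddb\varphi(v)<C_0$, and (K2) gives $v\in\cF_k$. Put
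$$J'=J\cup\{k\},\qquad e=n-|J'|c.$$
Then $v\in\cF_{J'}$, $\dim W=\max(e,0)+1$ and $q_{J'}=\max(e-c,0)+1$. We choose $W'$ of dimension $q_{J'}$ as follows.
\begin{itemize}
\item If $e\geq c$, we take $W'\subset W\cap\ker df$ and use (a).
\item If $0<e<c$, then $|J'|=a$ and $\dim W=b+1$. We take a line $W'$ with $df(W')\subset\cN'_x$ and use (d).
\item If $e\leq0$, we take $W'=W$ and use (c).
\end{itemize}
In each case $(v,W',P)$ has type $J'$. This proves the claim.

Summing (\ref{key}) over $w=w_j$ gives $\sum_jQ(P_{w_j})\leq0$. By (\ref{coercive}), the restriction of $P$ to $W'$ is bounded independently of $t$ and $\eps$. Let $t\to\infty$. By (\ref{key}), a limit configuration has $df(v)=df(w)=P_w(f)=0$ for all $w\in W'$, so it is tangent to $f$. It satisfies (B2) and (B3) at stage $k$, and $Q(P_w)+\eps\sum_jQ(P_{w_j})\leq0$ for unit $w$. Letting $\eps\to0$ we obtain (B1) as well.
\end{proof}

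\subsection{Proof of the main theorem}

We first show that, for every multidegree with all $d_i$ large, some tuple of that multidegree is not $0$-obstructed. Suppose on the contrary that there is a divergent sequence of multidegrees for which all tuples are $0$-obstructed. We prove by induction on $1\leq k\leq K$ that every split $f$, with $X_f$ in the interior of $Y$, is $k$-obstructed.

For $k=1$ we apply Proposition \ref{step} to the given sequence. Its hypothesis holds for the following reason. A pair admissible for $(F_i^0F_i^1)_i$ is admissible for $(F_i^0)_i$, and an operator tangent to $(F_i^0)_i$ is tangent to $(F_i^0F_i^1)_i$.

For $k>1$ we use the multidegrees $(d,\dots,d)$ with $d$ prime to $D$. Then $d$ and $d+D$ are coprime, so $(F_i^0F_i^1)_i$ is split, and the induction hypothesis applies to it.

In particular $f^*$ is $K$-obstructed, and the admissible pair $(\omega,0)$ has a $K$-bad configuration. By (B2), this contradicts the first point of Lemma \ref{choice}.

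Hence, for every large multidegree, there are a tuple $f$ and an admissible pair $(\omega',\varphi)$ with no $0$-bad configuration tangent to $f$. This pair is admissible for all $f'$ close to $f$. It has no $0$-bad configuration tangent to $f'$ either, for such configurations would accumulate, by (\ref{coercive}), to one tangent to $f$. By Bertini's theorem, a nonempty open set of these $f'$ define smooth complete intersections $X$. On each of them, $\omega'$ restricts to a K\"ahler metric.

Let $v\in T_xX$ be a unit vector. Suppose that $B_v$ is semipositive on a subspace $W\subset T_xX$, where $W=\bC v$ or $\dim W=q$. In normal coordinates on $X$, set $P_w=\partial_v\partial_w$. By (\ref{curv}), the configuration $(v,W,P)$ is $0$-bad, and it is tangent to $f'$. This is impossible. Thus $B_v(v)<0$, and $B_v$ has at least $n-q+1=\min(c,n)$ negative eigenvalues. Together with section \ref{obstruction}, this proves Theorem \ref{main}.\qed

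\subsection{The cotangent bundle of a generic complete intersection}

Although the metrics are constructed on a Euclidean open set, their cohomological consequences extend to a Zariski open one.

\begin{corollary}
Let $X\subset M$ be a generic complete intersection of codimension $c$, with all degrees at least $d_0$. For every coherent sheaf $\mathcal G$ on $X$,
$$H^j(X,S^m\Om_X\otimes\mathcal G)=0\quad\text{for }j>\max(n-c,0)\text{ and }m\gg0.$$
\end{corollary}

\begin{proof}
Take first $X$ as in Theorem \ref{main}. At a point $[v]$, the curvature of $\cO_{\bP(\Om_X)}(1)$ is the direct sum of the Fubini--Study form of the fibre and of $-B_v/|v|^2$. So it has at most $q-1$ nonpositive eigenvalues. By the vanishing theorem of Andreotti and Grauert \cite{AG62}, this line bundle is $(q-1)$-ample: its high powers kill the cohomology of any coherent sheaf in degrees above $q-1$. In characteristic zero, this property is Zariski open in smooth projective families with connected fibres \cite[Sections 6 and 8]{Tot13}. We conclude by taking direct images on $X$.
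\end{proof}

For $c\geq n$ the corollary says that $\Om_X$ is ample, and we recover the theorem of \cite{BD18,Xie18} over $\bC$.

\begin{thebibliography}{AnG24}

\bibitem[AnG24]{AnG24} M. Ancona and D. Gayet, \emph{On the curvatures of random complex submanifolds}, arXiv:2412.02486.

\bibitem[AG62]{AG62} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).

\bibitem[Bro14]{Bro14} D. Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, Compos. Math. 150 (2014); arXiv:1101.3394.

\bibitem[Bro17]{Bro17} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES 126 (2017).

\bibitem[BD18]{BD18} D. Brotbek and L. Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. 212 (2018).

\bibitem[CR18]{CR18} I. Coskun and E. Riedl, \emph{Effective bounds on ampleness of cotangent bundles}, arXiv:1810.07666.

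\bibitem[Deb05]{Deb05} O. Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. 141 (2005).

\bibitem[Den20]{Den20} Y. Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[DX26]{DX26} Y.-H. Du and S.-Y. Xie, \emph{Ample vector bundles without Griffiths-semipositive metrics}, arXiv:2609.26504.

\bibitem[HL83]{HL83} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983).

\bibitem[Moh22]{Moh22} J.-P. Mohsen, \emph{Construction of negatively curved complete intersections}, Duke Math. J. 171 (2022); arXiv:1805.10411.

\bibitem[Sch92]{Sch92} M. Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. 1 (1992).

\bibitem[SZ05]{SZ05} B. Shiffman and M. Zaidenberg, \emph{New examples of Kobayashi hyperbolic surfaces in $\bP^3$}, Funct. Anal. Appl. 39 (2005).

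\bibitem[Siu15]{Siu15} Y.-T. Siu, \emph{Hyperbolicity of generic high-degree hypersurfaces in complex projective space}, Invent. Math. 202 (2015).

\bibitem[Sul76]{Sul76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem[Tot13]{Tot13} B. Totaro, \emph{Line bundles with partially vanishing cohomology}, J. Eur. Math. Soc. 15 (2013).

\bibitem[Xie18]{Xie18} S.-Y. Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. 212 (2018).

\end{thebibliography}

\end{document}
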